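# MAGNETIC ORDER AND SPIN STIFFNESS AT POSITIVE TEMPERATURE IN THE EASY-PLANE DOUBLE-EXCHANGE METAL

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

The large spin-wave stiffness of La$_{0.7}$Sr$_{0.3}$MnO$_3$ is usually read as a measure of the electron transfer energy. This reading rests on spin-wave expansions about an assumed ordered state. We establish both the order and the value of the stiffness for the cubic double-exchange model with classical core spins, infinite Hund coupling and an arbitrarily weak single-ion easy-plane anisotropy. For every chemical potential inside the band, ferromagnetic long-range order is present at all sufficiently low positive temperatures. The thermodynamic stiffness equals one twelfth of the magnitude of the band energy per site, up to a correction which vanishes with the temperature, uniformly for large volumes. The spins are coupled only through electrons with a three-dimensional Fermi surface, and the broken symmetry is continuous. Berry phases and vortices are included, and no reflection positivity is used.

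## INTRODUCTION

Ferromagnetism in the doped manganites has been attributed to double exchange since the 1950's [1]. An electron hops most easily between ions whose core spins are parallel, so the kinetic energy favors alignment. Martin *et al.* [2] measured a spin-wave stiffness $D=188\pm8$ meVÅ$^2$ in La$_{0.7}$Sr$_{0.3}$MnO$_3$ and inferred a large transfer energy. They resolved no spin-wave gap, and they determined the structure to be $R\bar3c$, which permits a uniaxial magnetic anisotropy.

At zero temperature and to leading order in $1/S$, the stiffness is proportional to the band energy [3]. Quantum corrections [4] and variational upper bounds [5] are also known. These calculations start from the ferromagnetic state. Proofs of metallic ferromagnetism, such as those of Ref. [6], concern ground states of chains or of special band structures.

Continuous symmetry breaking at positive temperature has been proved for localized spins by reflection positivity [7], duality [8] and renormalization [9], and recently for the quantum Heisenberg ferromagnet [10]. The closest result for electrons that we know of is that of Mishra and Senthilkumar [11]. They obtain Néel order at positive temperature in the strongly coupled half-filled Hubbard model, an insulator, in four or more dimensions. A metal presents a further difficulty. Its electrons generate many-spin interactions of both signs, whose range diverges on cooling.

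Here we prove long-range order, and determine the stiffness, in a three-dimensional double-exchange metal at positive temperature. We write the Gibbs measure as a mixture of nearly Gaussian measures carrying defects, and restore convexity by integrating out the defects one scale at a time. Partial integration [12] and mixtures of log-concave measures [13] have been used for nonconvex interface models. The hierarchical grouping of defects goes back to Fröhlich and Spencer [8].

## MODEL

Each site of the torus $(\mathbb Z/L\mathbb Z)^3$ carries a unit vector $\mathbf S_x$, with normalized spinor $z_x$. At infinite Hund coupling the electrons have the nearest-neighbor hopping matrix $H_{xx'}=-t\langle z_x|z_{x'}\rangle$. We set $t=k_B=1$ and $\beta=1/T$. Tracing out the electrons at chemical potential $\mu$ gives the spin distribution $e^{-\beta F}\prod_x d\mathbf S_x/Z$, where

$$F=\operatorname{Tr}f(H)+\Delta\sum_x\big(S_x^{(3)}\big)^2,\qquad f(E)=-T\log\big(1+e^{-\beta(E-\mu)}\big).\tag{1}$$

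For parallel spins the band is $\epsilon_k=-2\sum_i\cos k_i$. Its ground-state energy per site is $-6K$, with

$$K=\int_{\epsilon_k<\mu}\cos k_1\,\frac{d^3k}{(2\pi)^3}>0\qquad(-6<\mu<6).$$

The stiffness is the helicity modulus [14]. On each bond in direction 1, insert a spin rotation by $\alpha/L$ about the third spin axis. If $Z_\alpha$ is the resulting partition function, put $\Upsilon_L=-(T/L)\,\partial_\alpha^2\log Z_\alpha|_{\alpha=0}$.

**Theorem.** *Let $-6<\mu<6$ and $\Delta>0$. There are $T_0>0$ and $C<\infty$ such that, for $0<T<T_0$ and all $L\ge L_0(T)$,*

$$\langle\mathbf S_x\cdot\mathbf S_{x'}\rangle\ge1-CT\quad\text{for all sites }x,x',\tag{2}$$

$$|\Upsilon_L-K/2|\le CT^{1/10}.\tag{3}$$

Below, $c$ and $C$ are positive constants depending only on $\mu$ and $\Delta$. We take $T$ small, then $L$ large, and $|\alpha|\le L^{-5}$. Lattice distances are in the maximum norm. We abbreviate

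$$\rho=K/2,\quad\delta=T^{2/5},\quad R=\lceil\beta^2\rceil,\quad\varepsilon_0=T^{1/10},\quad\chi=(\log\beta)^{-2}.$$

A spin with latitude $y$ and longitude $\varphi$ has spinor $\big(\cos(\tfrac\pi4-\tfrac y2)e^{-i\varphi/2},\,\sin(\tfrac\pi4-\tfrac y2)e^{i\varphi/2}\big)$. On a bond $b=(x,x')$ with $a_b=\varphi_{x'}-\varphi_x$, the overlap is

$$G_b(y,a)=\cos\frac{y_x-y_{x'}}2\cos\frac{a_b}2-i\sin\frac{y_x+y_{x'}}2\sin\frac{a_b}2.\tag{4}$$

Adding $2\pi$ to $a_b$ reverses its sign.

## ELECTRONS

For bond amplitudes $|G_b|\le1$, let $H[G]$ be the Hermitian matrix with entries $-G_b$, and let $H_0=H[1]$. Products of amplitudes are taken bond by bond.

The function $f$ is analytic and bounded within distance $\pi T/2$ of $[-6,6]$, so its Chebyshev coefficients are $O(e^{-cn/\beta})$. Truncate the series at degree $R$ and subtract an exponentially small multiple of $E^2$. This gives a polynomial $p$, concave on $[-6,6]$, such that $f-p$ and its first two derivatives are $O(e^{-c\beta})$.

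The function $P(G)=\operatorname{Tr}p(H[G])$ is concave in $G$. It is a sum over closed walks of length at most $R$, and

$$dP=-2\operatorname{Re}\sum_b\gamma_b\,dG_b,\qquad\gamma_b=p'(H[G])_{x'x},\qquad|\gamma_b|\le2.$$

**Lemma 1.** *(a) If $1\le r\le\beta$ and $|G-1|\le1/r$ within distance $r$ of $b$, then $|\gamma_b-K|\le Cr^{-1/8}$.*

*(b) If $|G-1|\le C\delta^2$ everywhere, the second derivative of $P$ in a direction $\dot G$ has modulus at most $C\beta\delta\sum_b|\dot G_b|^2$.*

*Proof.* Fixing $k_2$ and $k_3$ shows that an interval of length $\eta$ contains a fraction at most $C(\sqrt\eta+1/L)$ of the levels of $H_0$.

(a) Let $\eta=r^{-1/4}$. Choose a smooth step $q_1$ and a smooth bump $q_2$ at $\mu$, both of width $\eta$, with $|p'-q_1|\le q_2+C/r$. Under $H_0$, a particle started at an endpoint of $b$ has root-mean-square displacement at most $C|s|$ at time $s$. By Duhamel's formula its evolutions under $H$ and $H_0$ differ by at most $C|s|(1+|s|)/r$.

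Fourier transformation then shows that the entries of $q_i(H)$ and $q_i(H_0)$ at the endpoints of $b$ differ by at most $C/(r\eta^2)$. Moreover $q_1(H_0)_{x'x}=K+O(\sqrt\eta)$ and $q_2(H_0)_{xx}=O(\sqrt\eta)$. Cauchy–Schwarz bounds the entry of $(p'-q_1)(H)$ by the diagonal entries of $q_2(H)+C/r$, which proves (a).

(b) The divided differences of $p'$ obey $|p'(E)-p'(E')|/|E-E'|\le g(E)$, with $g(E)=C/(T+|E-\mu|)$. The second derivative is therefore bounded by
$$\operatorname{Tr}g(H)\dot H^2\le C\max_x g(H)_{xx}\sum_b|\dot G_b|^2.$$
Take $\eta=C\delta^2\ge\max(T,\|H-H_0\|)$. Then $(H_0-\mu)^2+\eta^2\le3[(H-\mu)^2+\eta^2]$. Operator monotonicity gives $g(H)\le C\beta\eta\,[(H_0-\mu)^2+\eta^2]^{-1/2}$, whose diagonal entries are at most $C\beta\sqrt\eta$. ∎

The next lemma shows that every spin texture costs energy, even on a slightly perturbed background.

**Lemma 2.** *Let $|\bar G|\le1$ and $|\bar G-1|\le C\delta^2$. For any spins, put $G_b=\langle z_x|z_{x'}\rangle$ and $\Gamma=P(\bar GG)-P(\bar G)$. Then*

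$$\Gamma+\Delta\sum_x\big(S_x^{(3)}\big)^2\ge c\chi\Big[\sum_b|\mathbf S_x-\mathbf S_{x'}|^2+\sum_x\big(S_x^{(3)}\big)^2\Big].\tag{5}$$

*Proof.* We have $H[\bar GG]=\sum_{i=1,2}z_i^\dagger H[\bar G]z_i$, where $z_i$ is the diagonal matrix of the $i$th spinor components. Jensen's trace inequality gives $\Gamma\ge0$. (For one hole in a spiral this convexity appears in Ref. [15].)

Consider planar spins first. Take $|a_b|\le\pi$, so that $G_b=s_b\cos(a_b/2)$ with $s_b=\pm1$. Let $N$ count the bonds with $|a_b|>\delta_1$, where $\delta_1$ is a small constant. We prove

$$\Gamma\ge c\sum_b a_b^2-CN\log\beta,\qquad\Gamma\ge cN-C\delta\sum_b a_b^2.\tag{6}$$

*First inequality.* At most $4N$ plaquettes have sign product $-1$. Suppose that a box with sides between $n$ and $2n$ contains $v$ of them. Choose a coordinate plane containing at most $v/n$. Gauge away the signs on all bonds normal to it, and use an axial gauge within it. Each parallel plane then has at most $Cv$ negative bonds.

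Removing the signs in the box is thus a perturbation of rank at most $Cnv$. By eigenvalue interlacing, it changes the trace of $q(H_{\rm box})$ by at most $Cnv\int|q'|$.

If $q$ is a polynomial of degree at most $n$, then
$$\operatorname{Tr}q(H)=n^{-3}\sum_{\rm boxes}\pm\operatorname{Tr}q(H_{\rm box}).$$
The sum runs over all boxes with sides $n_i\in\{n,2n\}$, with a minus sign for each short side. Indeed, a walk with extents $w_i$ lies in $\prod_i(n_i-w_i)$ boxes of a given shape. Removing all signs therefore changes $\operatorname{Tr}q(H)$ by at most $CnN\int|q'|$.

Since $p'$ is bounded and monotone, Jackson's theorem approximates it in $L^1$ within $C2^{-j}$ by polynomials of degree below $2^j$. Telescoping over $2^j\le 2R$ shows that removing the signs changes $P$ by at most $CN\log\beta$.

Next replace $\cos(a_b/2)$ by 1 on the $N$ exceptional bonds, at cost $CN$. Interpolate the remaining factors linearly to 1. If $\delta_1$ is small, Lemma 1(a) gives $\operatorname{Re}\gamma_b\bar G_b\ge K/2$ throughout, and the first inequality follows.

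*Second inequality.* Up to an affine term, $p(E)=\int(-p''(\zeta))\min(E-\zeta,0)\,d\zeta$. Thus $\Gamma$ is a positive mixture of nonnegative quantities $\Gamma_\zeta$, with weight at least $1/2$ within $CT$ of $\mu$. It suffices to treat such $\zeta$.

Put $h=H[\bar G]-\zeta$, $U=e^{i\varphi}$ and $h'=UhU^\dagger$. The matrix $H[\bar GG]-\zeta$ is gauge equivalent to $(h+h')/2$. Let $\Pi$ be the negative spectral projection of the latter, and write $h=h_+-h_-$. Then
$$2\Gamma_\zeta=\operatorname{Tr}(h_++h'_+)\Pi+\operatorname{Tr}(h_-+h'_-)(1-\Pi).$$
Insert $\Pi+(1-\Pi)$ in the Hilbert–Schmidt norm of $h_+^{1/2}h_-'^{1/2}$, and repeat with $h$ and $h'$ exchanged. This gives $48\Gamma_\zeta\ge\operatorname{Tr}(h_+h'_-+h'_+h_-)$.

Replace $h_\pm$ by the smaller operators $g_\pm(H[\bar G])$, where the fixed smooth functions $0\le g_\pm\le\frac12(E-\mu)_\pm$ vanish near $\mu$. Since $g_+g_-=0$,
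$$48\Gamma_\zeta\ge-\sum_{x,x'}(g_+)_{x'x}(g_-)_{xx'}|U_x-U_{x'}|^2.$$
By polynomial approximation, the kernels decay faster than any power, uniformly in $\bar G$. They differ from the kernels for $H_0$ by $O(\delta^2)$. We may therefore set $\bar G=1$ at cost $C\delta\sum a_b^2$. With the unitary Fourier transform, the right side becomes
$$2\sum_q|\hat U_q|^2\,L^{-3}\sum_kg_+(\epsilon_{k+q})g_-(\epsilon_k).$$

No translation $q\ne0$ preserves the Fermi sea, because its Fourier coefficient at each unit vector is $K\ne0$. By compactness, given $q_0>0$ we can choose $g_\pm$ so that the coefficient of $|\hat U_q|^2$ is at least $c$ for $|q|\ge q_0$. The part of $U$ selected by a smooth cutoff at $q_0$ has gradient at most $Cq_0$. For $q_0\ll\delta_1$ it follows that $N\le C\sum_{|q|\ge q_0}|\hat U_q|^2$. This proves (6).

Eliminating $N$ gives $\Gamma\ge(c/\log\beta)\sum a_b^2$ for planar spins. For latitudes $|y_x|\le\pi/2$, Eq. (4) and $|\gamma_b|\le2$ then give
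$$\Gamma\ge\frac{c}{\log\beta}\sum_b a_b^2-C\log\beta\sum_x y_x^2.$$
Multiply the right side by a small multiple of $1/\log\beta$, as is permitted by $\Gamma\ge0$. Adding the anisotropy gives (5). ∎

## DEFECTS

**Coordinates.** Each interval $\pi n+(-\frac\pi2,\frac\pi2)$ of latitudes covers the sphere once. Choose independent integers $n_x$ and $n_b$ with weights $e^{-\lambda\beta n^2}$, where $\lambda$ is a small constant. Place the latitude at $x$ in interval $n_x$. Place the longitude difference $a_b$, including the twist, in $2\pi n_b+(-\pi,\pi]$. This does not alter the distribution of the spins.

To avoid the zeros of the area element, write the latitude as $\hat y(y)$. This odd increasing map is the identity except within $T$ of $\frac\pi2+\pi\mathbb Z$, where it makes $\nu(y)=|\cos\hat y|\,\hat y'$ constant. Then $|\hat y-y|\le T$ and $0\le-\log\nu\le Cy^2\log\beta$.

Write $\sigma=(y,a)$ and $\hat\sigma=(\hat y,a)$, and let the index $i$ run over sites and bonds. We use the norm
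$$\tfrac12\|\sigma\|^2=\sum_be_b(\sigma)+\Delta\sum_xy_x^2,\qquad e_b=\frac\rho2\big[a_b^2+(y_x-y_{x'})^2\big],$$
which is equivalent to the $\ell^2$ norm. Orthogonality will refer to this norm.

The allowed $\sigma$ fill cosets, which we call *sheets*, of the space $\mathcal E=\{(y,d\varphi)\}$. All sheets carry the same multiple of Lebesgue measure. A sheet is labeled by the plaquette sums $da\in2\pi\mathbb Z$ and three winding numbers. A plaquette with $da\ne0$ is a *vortex*, and a field without vortices is *closed*.

The hopping amplitudes are $s_bG_b(\hat\sigma)$, where the signs are fixed on each sheet and have plaquette product $(-1)^{da/2\pi}$. Apart from $\operatorname{Tr}(f-p)(H)$, the energy is
$$W(\sigma,s)=P(sG(\hat\sigma))+\sum_x\big[\Delta\sin^2\hat y_x-T\log\nu(y_x)\big]+\lambda\sum_in_i^2.$$
It is even in $\sigma$. Using $1-\cos u\cos v\le2-\cos u-\cos v$, we fix $\lambda$ so that

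$$2K(1-\operatorname{Re}G_b(\sigma))+\lambda n_b^2\le e_b(\sigma),\qquad\Delta\sin^2y_x+\lambda n_x^2\le\Delta y_x^2.\tag{7}$$

**A convex reference energy.** Let $\bar\sigma_i=\theta(\sigma_i)$, where $\theta$ is smooth and odd and equals the identity on $[-2\delta,2\delta]$. We require $|\theta(u)|\le\min(|u|,3\delta)$, $|\theta'|\le1$ and $|\theta''|\le C/\delta$.

Let $\psi$ be smooth and even and vanish on $[-\delta,\delta]$. We require $0\le\psi''\le C\varepsilon_0$, and $\psi(u)\ge C_1\varepsilon_0u^2$ for $|u|\ge2\delta$, with $C_1$ large. Define

$$V(\sigma)=\tfrac12\|\sigma\|^2+\big[W(\bar\sigma,1)-\tfrac12\|\bar\sigma\|^2\big]+\sum_i\psi(\sigma_i).\tag{8}$$

On the cube $|\sigma_i|\le3\delta$ we have $G-1=O(\delta^2)$ and $\partial G=O(\delta)$. Lemma 1(a) gives $\gamma_b=K+O(\varepsilon_0)$, and the second-order response of Lemma 1(b) is $O(\beta\delta^3)=O(\varepsilon_0)$. Expanding (4), we find that $W(\cdot,1)-\frac12\|\cdot\|^2$ has first partial derivatives $O(\varepsilon_0\delta)$ and Hessian $O(\varepsilon_0)$ on this cube. Hence, everywhere,

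$$(1-C\varepsilon_0)\|v\|^2\le\partial_v^2V\le(1+C\varepsilon_0)\|v\|^2.\tag{9}$$

A *defect* is an index with $|\sigma_i|>\delta$. Linking defects at distance at most $2R$ divides them into *clusters* $\mathcal C$. Every vortex has a defective bond, and so belongs to a cluster.

Expand $V-W$ in site terms, bond terms and closed walks. A term vanishes unless its bounding box contains a defect, and no such box meets two clusters. Thus
$$V-W=\sum_{\mathcal C}X_{\mathcal C},$$
where $X_{\mathcal C}$ is even and depends only on $\sigma$ within distance $R$ of $\mathcal C$.

**Lemma 3.** *(a) If $\mathcal C$ has no vortex, then $X_{\mathcal C}\ge0$.*

*(b) Let $Q$ be a union of clusters containing all vortices, and let $r_*=\beta^{1/20}$. If $\sigma^*$ lies on the sheet of $\sigma$ and agrees with $\sigma$ within $2r_*$ of $Q$, then*

$$\sum_{\mathcal C\subset Q}X_{\mathcal C}(\sigma)\le(\tfrac12-c\chi)\|\sigma^*\|^2+T.\tag{10}$$

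*Proof.* In both parts, set $\sigma_i=0$ at all defects outside the clusters considered. The quantity to be bounded is then $V(\sigma)-W(\sigma,s)$. In (a) we can take $s=1$, and in (b) we keep the original signs. Write $G=G(\sigma)$, $\bar G=G(\bar\sigma)$ and $G^*=G(\sigma^*)$.

Let $\Sigma$ be the sum of $\sigma_i^2$ over indices with $|\sigma_i|>2\delta$. The terms containing $\nu$, and the distinction between $\hat y$ and $y$, contribute $O(\varepsilon_0\Sigma)$.

(a) Concavity at $\bar G$ and Lemma 1(a) give
$$P(G)-P(\bar G)\le2K\sum_b\operatorname{Re}(\bar G_b-G_b)+C\varepsilon_0\Sigma.$$
Apply (7) to each bond and site on which $\sigma\ne\bar\sigma$. At $\bar\sigma$, the two sides of (7) differ by $O(\delta^4)$. Therefore $V-W\ge\sum_i\psi(\sigma_i)-C\varepsilon_0\Sigma$, with $C$ independent of $C_1$. This is nonnegative for large $C_1$.

(b) Let $\Gamma=P(\bar G\,sG^*)-P(\bar G)$, and let $\tilde\gamma_b$ be $s_b\gamma_b$ evaluated at $sG$. Concavity at $sG$ gives
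$$P(\bar G)-P(sG)\le-\Gamma+2\operatorname{Re}\sum_b\tilde\gamma_b(G_b-\bar G_bG_b^*).$$
If $b$ or one of its endpoints is in $Q$, the last bracket is $G_b(1-\bar G_b)$. Otherwise it is $G_b(1-G_b^*)$. We replace $\tilde\gamma_bG_b$ by $K$, estimating the error in two cases.

- Suppose that $|\sigma_i|\le c/r_*$ within distance $r_*+1$ of $b$. The signs can be gauged away there, and Lemma 1(a) applies. These bonds give a total error at most $Cr_*^{-1/8}\|\sigma^*\|^2$.
- There are at most $Cr_*^5\|\sigma^*\|^2$ other bonds. They lie where $\sigma^*=\sigma$, so each gives an error at most $C\delta^2$.

Both errors are $o(\chi)\|\sigma^*\|^2$, as is $\sum_i\psi(\sigma_i)$. Insert the result in (8). Apply (7) to $\bar\sigma$ on the bonds and sites touching $Q$, and to $\sigma^*$ on the others. This gives
$$V-W\le\big(\tfrac12+o(\chi)\big)\|\sigma^*\|^2-\Big[\Gamma+\Delta\sum_x\sin^2y_x^*+\lambda\sum_i(n_i^*)^2\Big].$$
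The amplitudes $sG^*$ are overlaps of actual spins, apart from the twist, whose effect is $O(L^2|\alpha|)\le T$. By Lemma 2, the bracket controls the reduced latitudes and longitude differences, while its last term controls the integer parts. It is thus at least $c\chi\|\sigma^*\|^2-T$. ∎

**The remaining interaction.** Divide the torus into a grid of blocks with sides between $R$ and $2R$. Assign each bond to the block of its first site. For a set $Y$ of blocks put
$$u_Y=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}\operatorname{Tr}(f-p)(H|_{Y'}).$$
Then $\sum_Yu_Y=\operatorname{Tr}(f-p)(H)$, and $u_Y=0$ unless $Y$ is connected.

For a polynomial, the alternating sum retains only walks visiting every block of $Y$. These have length at least $cR(|Y|-8)$. Chebyshev approximation therefore gives $\beta|u_Y|\le\omega_Y:=e^{-c\beta|Y|}$.

Up to a constant independent of $\alpha$, the exact weight is now
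$$e^{-\beta V}\prod_{\mathcal C}e^{\beta X_{\mathcal C}}\prod_Ye^{\omega_Y-\beta u_Y}.$$
For each $Y$ and each vortex-free cluster, write its factor as $1+(\text{factor}-1)$, and expand. Call the object *selected* when the second term is taken. Clusters with vortices are always selected. By Lemma 3(a), every term is nonnegative.

Mark the blocks which belong to a selected $Y$ or lie within $3R$ of a selected cluster. Give a marked block the mass $m(B)=\max(1,\lceil\max_{i\in B}|\sigma_i|\rceil)$, and put $m(B)=0$ elsewhere. Let $A$ be the support of $m$, and let $|m|=\sum_Bm(B)$.

Whether a given set is a cluster is decided within $2R$ of that set. Collecting terms therefore gives

$$Z_\alpha=\sum_mZ_\alpha(m),\qquad Z_\alpha(m)=\int_Ae^{-\beta V}\prod_Iw_I.\tag{11}$$

Here $\int_A$ is the integral over all sheets whose vortices lie in $A$, and $I$ runs over the components of touching blocks of $A$. The weight $w_I\ge0$ depends only on $m$ and $\sigma$ in $I$, and it vanishes unless $|\sigma_i|\le m(B)$ in each block $B$ of $I$. If $I$ has diameter below $L/2$, then $w_I$ is even and independent of $\alpha$.

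## SCREENING

Let $\mathcal X(A)$ be the vector space of real fields with $da=0$ outside $A$. Call a function on this space *$(\varepsilon,r)$-regular* if

- it is even and smooth, with $(1-\varepsilon)\|v\|^2\le\partial_v^2V\le(1+\varepsilon)\|v\|^2$;
- it is a sum of terms, each depending on coordinates in a set of diameter at most $r$.

For a subspace $\mathcal F$, let $E_{\mathcal F}$ denote the average over $\sigma+\mathcal F$ with weight $e^{-\beta V}$. Let $\Phi_{\mathcal F}(\sigma)=-T\log\int_{\sigma+\mathcal F}e^{-\beta V}$. The Brascamp–Lieb inequalities [16] and differentiation under the integral give

$$(1-\varepsilon)\operatorname{dist}(v,\mathcal F)^2\le\partial_v^2\Phi_{\mathcal F}\le(1+\varepsilon)\operatorname{dist}(v,\mathcal F)^2,\tag{12}$$

$$|\partial_vE_{\mathcal F}h-E_{\mathcal F}\partial_vh|=\beta|\operatorname{Cov}(h,\partial_vV)|\le\frac{\operatorname{Lip}_{\mathcal F}(h)\operatorname{Lip}_{\mathcal F}(\partial_vV)}{1-\varepsilon}.\tag{13}$$

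Here $\operatorname{Lip}_{\mathcal F}$ is the Lipschitz constant along $\sigma+\mathcal F$.

We also use the lattice Poincaré lemma. A vorticity field supported in a cube of side $\ell<L/2$ is the curl of a bond field supported in a slightly larger cube. This *filling* is bounded by $C\ell^2$ times the largest vorticity, and it can be taken in $2\pi\mathbb Z$ when the vorticity is.

Given an integer $k\ge0$ and a range $r\ge R$, put

$$M=\beta4^k,\quad J=\lceil C_2\log(\beta2^k)\rceil,\quad\ell_j=M^{j+1}r,\quad d=10\ell_J,\quad r'=2^{k+2}d,\tag{14}$$

with $C_2$ large. Link marked blocks at distance at most $d$. An *island* is a linked class of total mass at most $2^k$. For an island $I$, let $w_I$ be the product of its weights and $I(\ell)$ its $\ell$-neighborhood. Let $A'$ be $A$ with all islands removed. We ignore markings for which some $w_I$ vanishes almost everywhere.

**Lemma 4.** *Let $V$ be $(\varepsilon,r)$-regular on $\mathcal X(A)$, with $\varepsilon\le1/10$ and $r'\le L/4$. There is an $(\varepsilon+T2^{-k},r')$-regular $V'$ on $\mathcal X(A')$ such that, for every $\alpha$,*

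$$\int_AO\,e^{-\beta V}\prod_{\text{islands }I}w_I=\int_{A'}O\,e^{-\beta V'}.\tag{15}$$

*Here $O\ge0$ is any function unchanged by adding a field which is supported in some $I(\ell_J)$ and has vorticity in $2\pi\mathbb Z$.*

*Proof.* Let $\mathcal Y_I(\ell)$ be the space of closed fields supported in $I(\ell)$, and let $\mathcal Y=\bigoplus_I\mathcal Y_I(\ell_J)$. Each $I(\ell_J)$ lies in a cube smaller than the torus, so $\mathcal Y\subset\mathcal E$.

For $\sigma\in\mathcal X(A')$, define $e^{-\beta\Phi(\sigma)}$ by integrating $e^{-\beta V}\prod w_I$ over $\sigma+\zeta$. The fields $\zeta$ are supported in $\bigcup_I I(\ell_J)$ and have vorticity in $2\pi\mathbb Z$, confined to the islands. Put
$$V'=\Phi+\tfrac12\|\operatorname{proj}_{\mathcal Y}\sigma\|^2+\text{constant}.$$
Filling the vortices of the islands and applying Fubini's theorem gives (15). The function $V'$ is even and has range at most $r'$, and $\Phi$ is constant along $\mathcal Y$. It remains to estimate $\partial_v^2\Phi$ for $v\perp\mathcal Y$.

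*Step 1: a harmonic field is small near an island.* Suppose that $v\in\mathcal X(A')$ is orthogonal to $\mathcal Y_I(\ell_j)$, with $1\le j\le J$. Inside $I(\ell_j)$, its bond components are harmonic and its site component solves the massive Laplace equation. Their squares are subharmonic. Hence $|v_i|\le C\ell_j^{-3/2}|v|_I$ in $I(\ell_j/2)$, where $|v|_I$ is the $\ell^2$ norm on $I(\ell_j)$.

The set $I(4\ell_{j-1})$ has volume at most $C2^k\ell_{j-1}^3$. Each of its components has diameter at most $C2^k\ell_{j-1}$, and so lies in a cube inside $I(\ell_j/2)$. There we write $v=(y,d\varphi)$, normalize $\varphi$ to vanish at one point, and multiply $y$ and $\varphi$ by a cutoff. This produces $e\in\mathcal Y_I(\ell_j)$ with

$$e=v\ \text{ on }I(2\ell_{j-1}),\qquad\|e\|\le\kappa|v|_I,\qquad\kappa=C(\beta2^k)^{-3/2}.\tag{16}$$

*Step 2: the states of an island are close together.* Take two of the above configurations for which $w_I\ne0$. Their difference is bounded by $2^{k+1}$ on $I$. Subtract fillings of its vorticity, one for each touching component of $I$. On each component the remainder has a potential with oscillation at most $(\beta2^k)^C$.

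Normalize these potentials and extend them, and the site variables, by zero. Adding the fillings back gives a field $\xi\in\mathcal X(A)$ which agrees with the difference on $I$. It is supported in $I(\ell_0)$ and satisfies $\|\xi\|\le(\beta2^k)^C$.

*Step 3: the influence of an island decays.* Let $\mathcal F_j$ consist of the fields in $\mathcal Y_I(\ell_j)$ which vanish on $I$. Put $h_0=\partial_\xi V$ and $h_j=E_{\mathcal F_j}h_{j-1}$. Then $h_j$ depends only on coordinates in $I(2\ell_j)$. Let $\Lambda_j$ be its Lipschitz constant in the directions $v\in\mathcal X(A')$ which vanish on $I$. We have $\Lambda_0\le2\|\xi\|$.

Given such a $v$, subtract its projection on $\mathcal Y_I(\ell_j)$, and then subtract the field $e$ of Step 1. The result $v'$ vanishes on $I(2\ell_{j-1})$, and $v-v'\in\mathcal F_j$. Thus $\partial_vh_j=\partial_{v'}h_j$ and $\partial_{v'}h_{j-1}=0$.

Since $v'+e\perp\mathcal F_j$, regularity gives $\operatorname{Lip}_{\mathcal F_j}(\partial_{v'}V)\le\|e\|+\varepsilon\|v'\|$. Equation (13) now yields $\Lambda_j\le\Lambda_{j-1}/2$.

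*Step 4: the Hessian.* For $v\perp\mathcal Y$, put $\tilde v=v-\sum_Ie_I$, using Step 1 with $j=J$. Then $\|\tilde v\|^2\le(1+C\kappa^2)\|v\|^2$, and translation by $\tilde v$ leaves every $w_I$ unchanged. Let $\mathcal F$ be the sum of the spaces $\mathcal F_J$ over the islands. Conditioning on the values of the field on the islands gives
$$\partial_v^2\Phi=\big\langle\partial_{\tilde v}^2\Phi_{\mathcal F}\big\rangle-\beta\operatorname{Var}(\partial_{\tilde v}\Phi_{\mathcal F}).$$
Since $\mathcal F\subset\mathcal Y$, Eq. (12) places the first term between $(1-\varepsilon)\|v\|^2$ and $(1+\varepsilon)\|\tilde v\|^2$.

By finite range, the islands are independent in this average, and $\partial_{\tilde v}\Phi_{\mathcal F}$ is a sum of functions of single islands. Steps 2 and 3 and Eq. (13) bound the oscillation of the $I$th function by
$$\sup|\partial_\xi\partial_{\tilde v}\Phi_{\mathcal F}|=\sup|\partial_{\tilde v}h_J|\le2\Lambda_{J-1}b_I.$$
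Here $b_I$ is the supremum of the norm of the gradient of $\partial_{\tilde v}V$ along $\mathcal F_J$, with the field outside $I(\ell_J)$ held fixed.

Different islands can approach these suprema simultaneously, and their spaces $\mathcal F_J$ are orthogonal. Hence $\sum_Ib_I^2\le4\|v\|^2$. The variance term is therefore at most $C4^{-J}(\beta2^k)^C\|v\|^2$, which is below $T2^{-k}\|v\|^2$ for large $C_2$. ∎

## MAGNETISM

Start with $r_0=R$ and $m_0=m$, and apply Lemma 4 for $k=0,1,\dots$. Denote the lengths in (14) by $d_k$ and $r_{k+1}$, and the marking which remains before step $k$ by $m_k$. Stop at the first index $k_*$ with $r_{k_*+1}>L/4$. By (9), all the successive energies are regular with $\varepsilon\le C\varepsilon_0$. The lengths satisfy

$$\log r_k\le C(k+\log\beta)^3.\tag{17}$$

Convexity at one scale now bounds the weight of all the defects which survive it.

**Lemma 5.** *Let $\tau=\beta^{1/6}$. If $k\le k_*$ and $m_k\ne0$, then*

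$$Z_\alpha(m)\le e^{-\tau|m_k|}Z_0(m-m_k).\tag{18}$$

*Proof.* Perform the first $k$ steps, obtaining $V'$. The same $V'$ represents $Z_0(m-m_k)$, as is seen by taking $O$ in (15) to forbid vortices in the support of $m_k$. In particular, $Z_0(m-m_k)\ge\int_{\mathcal E}e^{-\beta V'}$.

Expand the surviving weights again. Fix the union $Q$ of selected clusters and the selected sets $Y$. In each surviving block with $m(B)\ge2$, also fix an index with $|\sigma_i|>m(B)-1$. The corresponding weight is at most $\exp(\beta\sum_{\mathcal C\subset Q}X_{\mathcal C})\prod_Y3\omega_Y$.

Let $\mathcal F$ consist of the fields in $\mathcal E$ which vanish at these indices and within $2r_*$ of $Q$. If $N$ is the number of surviving blocks, the codimension $n$ of $\mathcal F$ in $\mathcal E$ is at most $Cr_*^3|Q|+N$. Put $\sigma^*=\sigma-\operatorname{proj}_{\mathcal F}\sigma$. Wherever the weight is nonzero,

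$$\|\sigma^*\|^2\ge c\delta^2|Q|+c\sum_{B\ {\rm surviving}}(m(B)-1)^2.\tag{19}$$

Form $\Phi_{\mathcal F}$ from $V'$. By evenness and (12), $\Phi_{\mathcal F}(\sigma^*)-\Phi_{\mathcal F}(0)$ lies between $\frac12(1\pm\varepsilon)\|\sigma^*\|^2$. Hence
$$Z_0(m-m_k)\ge e^{-\beta\Phi_{\mathcal F}(0)}(\pi/\beta)^{n/2}.$$

In $Z_\alpha(m)$, apply (10) and then integrate over $\mathcal F$. Since $\varepsilon\ll\chi$, the remaining integrand is at most $Ce^{-\beta\Phi_{\mathcal F}(0)}e^{-c\chi\beta\|\sigma^*\|^2}$. Divide the last exponent into four equal parts.

1. The first is bounded using (19).
2. The second gives a Gaussian integral at most $(C/\chi\beta)^{n/2}$ on each sheet.
3. The third bounds the sum over vorticities by $C^{|Q|}$, since these lie on at most $4|Q|$ plaquettes.
4. The fourth bounds the sum over windings by $C$. Indeed, at fixed vorticity, changing the winding by $\mathbf w\in\mathbb Z^3$ changes the mean of $a$ by $2\pi\mathbf w/L$.

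The term under consideration thus contributes to the ratio in (18) at most
$$C^{1+|Q|}(C/\chi)^{n/2}\exp\Big[-c\chi\beta^{1/5}|Q|-c\chi\beta\sum_{B\ {\rm surviving}}(m(B)-1)^2\Big]\prod_Y3\omega_Y.$$
Now $r_*^3=\beta^{3/20}$ and $N\le C|Q|+\sum_Y|Y|$. This expression is therefore at most $e^{-2\tau|m_k|}e^{-\tau|Q|}\prod_Ye^{-\tau|Y|}$. Summing the last two factors over $Q$, the sets $Y$ and the chosen indices gives at most $(CR^3)^N\le e^{\tau N}$. ∎

**Density of the defects.** Let $k\ge1$. For every $j<k$, each $d_j$-linked class of $m_k$ has mass greater than $2^j$.

Consider one $d_{k-1}$-linked class, of mass $n$. A minimal spanning tree of its blocks has at most $n2^{-j}$ edges longer than $d_j$. By (17), the product of the lengths of its block displacements is at most $e^{Cn\log^3\beta}$.

There are at most $C^n$ tree shapes and assignments of mass. Since $\sum_{x\ne0}|x|^{-4}$ converges on $\mathbb Z^3$, there are at most $e^{Cn\log^3\beta}$ choices of displacements. The root has at most $L^3$ positions. Summing over collections of classes, each with $n>2^{k-1}$, we obtain

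$$\sum_{\text{possible }m_k}e^{-\tau|m_k|/2}\le\exp(L^3p_k),\qquad p_k=e^{-\tau2^k/8}.\tag{20}$$

For $k=0$ the same bound follows by summing block by block.

Give $m$ the probability $Z_0(m)/Z_0$. Equations (18) and (20) show that $\langle e^{\tau|m_k|/2}\rangle\le\exp(L^3p_k)$. Jensen's inequality then gives

$$\langle|m_k|\rangle\le L^3p_k.\tag{21}$$

Call $m$ *screened* if $m_{k_*}=0$. At fixed $T$, Eq. (17) gives $k_*\ge c(\log L)^{1/3}$ for large $L$, so $p_{k_*}$ is smaller than any power of $1/L$. Hence

$$\sum_{m\text{ not screened}}Z_\alpha(m)\le Z_0\big(e^{L^3p_{k_*}}-1\big)\le L^{-100}Z_0.\tag{22}$$

**Windings.** For a screened marking, the final energy is regular on the space of all closed fields. Let $\Phi(\mathbf u)$ be the free energy of the coset of $\mathcal E$ with periods $\mathbf u\in\mathbb R^3$. The squared distance of this coset from $\mathcal E$ is $\rho L|\mathbf u|^2$. Evenness and (12) give

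$$Z_\alpha(m)=\sum_{\mathbf w\in\mathbb Z^3}e^{-\beta\Phi(2\pi\mathbf w+\alpha\mathbf e_1)},\qquad\Phi(\mathbf u)-\Phi(0)=\tfrac12\rho L|\mathbf u|^2\big(1+O(\varepsilon_0)\big).\tag{23}$$

The terms with $\mathbf w\ne0$ have relative weight $O(e^{-cL})$.

**Long-range order.** Take $\alpha=0$. Call a site *covered* if it is within $r_{k+1}$ of the support of $m_k$ for some $k<k_*$. By (17) and (21), the expected fraction of covered sites is at most $C\sum_kr_{k+1}^3p_k\le T$.

Suppose that $m$ is screened and that $x$ and $x'$ are not covered. Their longitude difference is the sum of $a$ along any path, modulo $2\pi$. For each island, the path can be chosen to avoid a cube containing $I(\ell_J)$. Thus $O=1-\mathbf S_x\cdot\mathbf S_{x'}$ is admissible in (15) at every step.

On the sheet $\mathcal E$, the final measure is even and uniformly log-concave. The Brascamp–Lieb inequality bounds its covariance by $(1-\varepsilon)^{-1}$ times that of the Gaussian $e^{-\beta\|\sigma\|^2/2}$. Therefore
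$$\big\langle y_x^2+y_{x'}^2+(\varphi_x-\varphi_{x'})^2\big\rangle\le CT\Big(1+L^{-3}\sum_{q\ne0}|q|^{-2}\Big)\le CT,$$
since the momentum sum is bounded in three dimensions.

Average over $x$ with $x'-x$ fixed. The covered sites, the unscreened markings and the nonzero windings contribute at most $CT$ to the mean of $O$. Translation invariance of the original spin distribution now gives (2).

**Stiffness.** Take $\alpha=L^{-5}$. Equations (22) and (23) give
$$\log(Z_\alpha/Z_0)=-\tfrac12\beta\rho L\alpha^2\big(1+O(\varepsilon_0)\big).$$
At fixed $T$, the Chebyshev series shows that $\partial_\alpha^jF=O(L^{3-j})$ for $1\le j\le4$, uniformly in the spins. Hence $\partial_\alpha^4\log Z_\alpha=O(L^8)$. Since $Z_\alpha$ is even, Taylor's theorem also gives
$$\log(Z_\alpha/Z_0)=-\tfrac12\beta\Upsilon_LL\alpha^2+O(L^8\alpha^4).$$
Comparing the two expressions proves (3) and completes the proof of the theorem. ∎

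## DISCUSSION

Equation (2) implies a ferromagnetic Bragg peak whose intensity approaches saturation on cooling. The anisotropy couples no two spins, so the exchange comes entirely from the electrons. The argument of Lemma 1(a), applied to a diagonal entry, shows together with (2) that the electron density tends to the band filling $n(\mu)$ as $T\to0$. Every filling $0<n<1$ is therefore covered, including $n=0.7$.

Equation (3) takes the infinite-volume limit at a fixed positive temperature. Restoring units, the stiffness is $Kt/2$ up to a vanishing correction, and this value does not depend on $\Delta$. Vortex loops, Berry phases and the long-range electronic interactions together cannot change its leading term.

The hydrodynamic relation $D=\Upsilon a^2/S$ [17], with $a$ now the lattice constant, converts this into the spin-wave value $D=Kta^2/2S$ of Ref. [3]. It applies at wave vectors where exchange dominates anisotropy. As an illustration, the data of Ref. [2] give $a=3.876$ Å and $S\approx1.8$, so that $Kt\approx45$ meV. Cauchy–Schwarz gives $K\le\sqrt{n(1-n)/6}$, which at $n=0.7$ requires $t\gtrsim0.24$ eV. This estimate assumes that the crystal is described by the model within its low-temperature regime, and it is not part of the theorem.

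The theorem concerns classical spins, one orbital and infinite Hund coupling. Our $T_0$ is not a useful estimate of the Curie temperature, and it tends to zero with $\Delta$. The exactly isotropic model and quantum core spins are not settled here. Nor do we address the role of the lattice near $T_C$, which Ref. [2] also left open.
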